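# A Strict Fisher–Huse Inequality for the Stiffness of Two-Dimensional Spin Glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zero-temperature domain wall energy of the two-dimensional Edwards–Anderson model is studied analytically. For periodic boundary conditions and any symmetric log-concave bond distribution, including the Gaussian, the stiffness exponent is proved to be strictly smaller than the Fisher–Huse value 1/2. We also prove that the scaled energy distribution does not vanish at the origin, and bound the stiffness exponent on both sides by the fractal dimension of the wall.

**Keywords:** spin glass, stiffness exponent, domain wall, droplet picture, log-concavity

## §1. Introduction

In the droplet picture [1] and the domain wall renormalization group [2], the low-temperature behavior of a spin glass is governed by the energy $E_W(L)\sim L^{\theta_S}$ of a wall across a sample of size $L$. In two dimensions, Kawashima and Aoki [3] estimated the stiffness exponent as $\theta_S=-0.290(10)$ and the fractal dimension of the wall as $D_W=1.28(2)$. Later computations have sharpened both numbers. The best proved upper bound, however, has to our knowledge remained $\theta_S\le(d-1)/2$, the value for a rigid wall that collects independent random energies. We show that in two dimensions this bound is not attained.

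We consider the Hamiltonian
$$\mathcal H=-\sum_{(ij)}J_{ij}S_iS_j .$$
The couplings are independent, with a common symmetric log-concave density of unit variance. The Gaussian, two-sided exponential and uniform distributions are examples. We write $[\cdots]$ for the bond average and $\|Y\|=[Y^2]^{1/2}$. Unless stated otherwise, the lattice is the $L\times L$ torus with $L\ge3$, and $E_W=|E_{AP}-E_P|$ is the change in ground-state energy when one direction is made antiperiodic.

**Theorem 1.** *There are absolute constants $\delta>0$ and $C$ such that, for all $L$,*
$$\|E_W(L)\|\le C\,L^{1/2-\delta}.$$

In §2 we review earlier results and study the distribution of excitation energies. In §3 we prove Theorem 1. In §4 we relate $\theta_S$ to $D_W$.

## §2. Excitation Energies for Log-Concave Bond Distributions

### 2.1 Earlier estimates and bounds

**Table I.** Selected results on $\theta_S$ in two dimensions.

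| Authors | Result | Status |
|---|---|---|
| McMillan; Bray & Moore [2] | $-0.281(5)$; $-0.291(2)$ | numerical |
| Fisher & Huse [1] | $\le 1/2$ | scaling argument |
| Aizenman & Fisher; Newman & Stein (see [4]) | $\le1/2$ | proved |
| Kawashima & Aoki [3] | $-0.290(10)$ | numerical |
| Khoshbakht & Weigel [5] | $-0.2793(3)$ | numerical |
| Chueng, Wang & Zhu [6] | $\le1/2$ | proved |
| present | $\le1/2-\delta$ | proved |

The earlier proofs add up the variances contributed by the bonds of the antiperiodic seam. Arguin, Newman and Stein [7] studied a different quantity, the energy difference between incongruent ground states, and bounded its fluctuations from below.

The works closest in method are those of Chatterjee [8] and of Basu Roy Chowdhury and Ganguly [9]. The first combined gauge symmetry with a spectral expansion to prove disorder chaos. The second showed that the spectrum of the two-point function has little weight on nearly straight lines, gaining a constant factor in its size. We exclude straightness at every scale, for the energy, and so gain a power. Turning a gain at each scale into an exponent is an idea familiar from Aizenman and Burchard [10].

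### 2.2 Gauge transformation and convexity

This subsection applies to any finite graph. Sets are added modulo 2. For a set $A$ of bonds put $J(A)=\sum_{b\in A}J_b$, and for a family $\mathcal A$ of such sets put $e(\mathcal A)=\min_{A\in\mathcal A}J(A)$. Minimizers are almost surely unique.

Let $J^B$ be obtained by reversing the couplings in $B$. It has the same law as $J$, and
$$J^B(A)=J(A+B)-J(B).\tag{2.1}$$

Let $\mathcal C$ be a family closed under addition, with minimizer $A^*$. For a nonempty family $\mathcal A$ define
$$X=\min_{A\in\mathcal A}J(A^*+A)-J(A^*).\tag{2.2}$$
If $\mathcal A$ is a coset of $\mathcal C$ other than $\mathcal C$ itself, then $X=e(\mathcal A)-e(\mathcal C)$. In this case we call $X$ a *sector difference*.

**Theorem 2.** *(i) The function $Q(s)=\Pr(X\ge s)$ is log-concave on $\mathbb R$.*

*(ii) A sector difference is symmetrically distributed, and $|X|$ has a density $\lambda\in(0,\infty)$ at zero. For all $s\ge0$,*
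$$2-e^{\lambda s}\le\Pr(|X|\ge s)\le e^{-\lambda s}.\tag{2.3}$$

*Proof.* (i) For $B\in\mathcal C$, the map $J\to J^B$ sends $A^*$ to $A^*+B$ and preserves $X$. Hence
$$Q(s)=|\mathcal C|\,\Pr\big(J(A)\ge0\ \ \forall A\in\mathcal C,\quad J(A)\ge s\ \ \forall A\in\mathcal A\big).$$
These inequalities define a convex set of pairs $(J,s)$, so its indicator times the density of $J$ is log-concave. Prékopa's theorem [11] states that integrating out some variables of a log-concave function leaves a log-concave function. This proves (i).

(ii) For $B\in\mathcal A$, the map $J\to J^B$ reverses the sign of $X$. Also, $X$ always equals one of finitely many nonzero linear forms in $J$, so it is absolutely continuous. Thus $Q(s)+Q(-s)=1$.

By (i), $Q$ has finite one-sided derivatives at zero, and by this symmetry they agree. Put $\lambda=-2Q'(0)$. The tangent to $\log Q$ at zero gives $Q(s)\le\frac12e^{-\lambda s}$ for all real $s$. Using this at $s$ and at $-s$ gives (2.3). The left inequality there excludes $\lambda=0$. ∎

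Integrating (2.3), with the lower bound restricted to $\lambda s\le\ln2$, gives
$$2\ln2-1\le\lambda[|X|]\le1,\qquad 2(1-\ln2)^2\le\lambda^2[X^2]\le2,\qquad\lambda^4[X^4]\le24.\tag{2.4}$$
If $q=\Pr(|X|\le s)>0$, then $\lambda s\ge\ln(1+q)\ge q\ln2$. Every sector difference therefore satisfies
$$\|X\|\le\frac{3s}{\Pr(|X|\le s)},\qquad [X^4]\le700\,[X^2]^2.\tag{2.5}$$

### 2.3 The scaling function at zero energy

If $A$ is the set of bonds with $S_iS_j=-1$, the energy is $-\sum_bJ_b+2J(A)$. These sets form a family $\mathcal B$ closed under addition. The antiperiodic condition replaces $\mathcal B$ by its coset containing the seam, so $E_W=2|X|$ for a sector difference $X$.

By (2.4), the density $\tilde P$ of $E_W/[E_W]$ obeys
$$2\ln2-1\le\tilde P(0)\le1$$
for every size and every dimension. The same holds for the cheapest droplet containing the central spin of a box with fixed boundary spins. For these excitations, the postulate $\tilde P(0)>0$ of the droplet picture [1] is thus a theorem.

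The wall of ref. [3] is created by constraints read off from the free ground state. Its energy is $2X$ with $X$ of the form (2.2), so part (i) applies to it.

## §3. The Stiffness Exponent in Two Dimensions

### 3.1 Defect energies

We regard bonds as edges of the dual torus, as in the matching formulation of the problem [12]. Let $\partial A$ be the set of dual sites of odd degree in $A$. For a set $T$ of dual sites of even size, put
$$F(T)=\min_{\partial A=T}J(A),$$
$$D(x,y)=F(\{x\}+\{y\})-F(\emptyset),\qquad V(y-x)=[D(x,y)^2].$$
Thus $2D(x,y)$ is the energy of changing the frustration of two plaquettes, when energies are minimized over the four periodic and antiperiodic conditions.

For $x\ne y$, $D(x,y)$ is a sector difference, so $V>0$. The function $V$ is invariant under quarter turns. For neighbors joined by $b$ we have $|D|\le|J_b|$, so $V\le1$.

Fix a set $\Omega$ of dual sites. A *split* is an unordered bipartition $U\,|\,\Omega\setminus U$. On even subsets $T\subset\Omega$ we have the Fourier expansion
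$$F(T)=f_0+\sum_Uf_U\,\chi_U(T),\qquad\chi_U(T)=(-1)^{|U\cap T|},$$
where the sum is over nontrivial splits. On a subset of $\Omega$, the coefficient of a split is the sum of the coefficients of its extensions.

By (2.1), reversing a set $B$ with $\partial B=T$ multiplies $f_U$ by $\chi_U(T)$. Distinct coefficients are therefore orthogonal. Calling $m_U=4[f_U^2]$ the *weight* of $U$, we get
$$V(y-x)=\sum_{U\text{ separates }x,y}m_U.\tag{3.1}$$
In particular,
$$V(y-x)+V(z-y)-V(z-x)=2\sum_{U\text{ separates }y\text{ from both }x,z}m_U.\tag{3.2}$$
So $V$ is subadditive and grows at most linearly. This corresponds to the known exponent 1/2.

### 3.2 Four defects

The next lemma is the standard exchange relation for matchings, known as the tropical Wick relation [13], written in Fourier variables.

**Lemma 1.** *Fix an even set $T$ and a four-point set $R=\{z_1,z_2,z_3,z_4\}$. Expand $T'\mapsto F(T+T')$ on the even subsets of $R$. Let $H,K,M$ be the coefficients of the splits $z_1z_4|z_2z_3$, $z_1z_2|z_3z_4$ and $z_1z_3|z_2z_4$. Then*
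$$\min(|H|,|K|)\le|M|.$$

*Proof.* Consider the four sums $F(T+T')+F(T+T'+R)$, one for each complementary pair. Let $A,A'$ be the minimizers in a smallest sum.

Since $\partial(A+A')=R$, the set $A+A'$ contains a path $\gamma$ from $z_1$ to another point of $R$. Each edge of $\gamma$ lies in exactly one of $A,A'$, so
$$J(A+\gamma)+J(A'+\gamma)=J(A)+J(A').$$
The new sets belong to a different complementary pair. Hence the smallest sum is attained at least twice.

Up to a common constant, the four sums are $2(H\xi+K\eta+M\xi\eta)$ with $\xi,\eta=\pm1$. If $|M|<\min(|H|,|K|)$, this expression has the unique minimizer $\xi=-\operatorname{sgn}H$, $\eta=-\operatorname{sgn}K$, a contradiction. ∎

### 3.3 Exclusion of linear growth

For a lattice vector $u$, let $u^\perp$ be its quarter turn and $u'=u+u^\perp$.

**Lemma 2.** *There are absolute constants $n=2^p$ and $\varepsilon\in(0,1/9)$ such that, whenever $0<2n|u|<L$, at least one of the following fails:*

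(a) $V(nu)\ge(1-\varepsilon)\,nV(u)$,

(b) $V(nu')\ge2(1-\varepsilon)\,V(nu'/2)$,

(c) $V(nu')\ge\frac43V(nu)$.

The plan is to show that, under these conditions, one four-point coefficient is close to a sector difference. Lemma 1 makes that coefficient nearly zero half of the time, which (2.5) forbids.

*Proof.* Assume (a)–(c) and put $w=V(nu)$. Let $\Omega$ consist of the two columns
$$x_i=iu^\perp,\qquad y_i=x_i+nu\qquad(0\le i\le n).$$
View $x_0,\dots,x_n,y_n,\dots,y_0$ as a polygon with $n$ left sides, $n$ right sides, a top and a bottom. Every split cuts an even number of sides.

Call a split *straight* if it cuts exactly two sides, which are not both left and not both right. The straight splits are the nontrivial ones among
$$U_{ij}=\{x_0,\dots,x_{i-1}\}\cup\{y_0,\dots,y_{j-1}\},\qquad0\le i,j\le n+1.$$
Here $U_{n+1,0}$ and $U_{0,n+1}$ both denote the split between the columns. There are fewer than $N=(n+2)^2$ straight splits. Two of them *cross* if the sides they cut are distinct and alternate around the polygon.

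Define
$$\rho=\sum_{U\text{ not straight}}|f_U|,\qquad\mu=\max\{|f_U|:U\text{ cuts a left or right side}\}.$$
Let $H,K,M$ be the coefficients of Lemma 1 for $T=\emptyset$ and the corners $(x_0,x_n,y_n,y_0)$. No straight split contributes to $M$, so $|M|\le\rho$.

*Step 1: $\rho$ and $\mu$ are small.* By (3.1) and (a), the splits that cut two or more left sides have total weight at most
$$\tfrac12\big(nV(u)-V(nu)\big)\le\varepsilon w.$$
The same holds on the right.

Every other nonstraight split cuts one left side, one right side, the top and the bottom, and so contributes to $M$. Now consider the four corners together with the center of the square. A split of these five points that contributes to $M$ separates the center from both ends of one diagonal. By (3.2), (b) and $V(nu')\le2w$,
$$4[M^2]\le2V(nu'/2)-V(nu')\le4\varepsilon w.$$
The nonstraight weight is thus at most $6\varepsilon w$. There are fewer than $2^{2n+1}$ splits, so the Cauchy–Schwarz inequality gives
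$$\|\rho\|\le2^n\sqrt{3\varepsilon w}.\tag{3.3}$$

Let $g$ be the pair of endpoints of a left or right side. If $U$ cuts this side, then $2|f_U|$ is at most the average over $T$ of $|F(T+g)-F(T)|$. By (2.1), each term has the law of $|D(0,u)|$. Apply Jensen's inequality, (2.5) and $V(u)\le2w/n$, and sum over the $2n$ sides. This gives $[\mu^4]\le350w^2/n$, so
$$\|\mu\|\le5n^{-1/4}\sqrt w.\tag{3.4}$$

*Step 2: large coefficients do not cross.* Call a straight split *retained* if $|f_U|>\rho$. Suppose that a retained split $U$ is crossed by some straight split. Then $U$ cuts two disjoint sides $z_1z_2$ and $z_3z_4$, listed in cyclic order.

Apply Lemma 1 to these four points with an arbitrary even $T\subset\Omega$, and call the coefficients $H',K',M'$. The straight splits contribute as follows:

- to $H'$, only $U$;
- to $K'$, exactly those that cross $U$;
- to $M'$, none.

The nonstraight contributions to the three coefficients have total absolute value at most $\rho$. Hence $|H'|>|M'|$, and Lemma 1 forces $|K'|\le|M'|$. It follows that
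$$\Big|\sum_{U'\text{ crosses }U}f_{U'}\chi_{U'}(T)\Big|\le\rho\quad\text{for every }T.$$
A Fourier coefficient is bounded by the maximum of the function, so each of these $|f_{U'}|$ is at most $\rho$. Thus no two retained splits cross.

*Step 3: $K$ is close to a sector difference.* Put $\eta(T)=\chi_{U_{n+1,0}}(T)$ and
$$Z=\min_{\eta(T)=-1}F(T)-\min_{\eta(T)=1}F(T).$$
This is a sector difference, with $\mathcal C=\{A:\partial A\subset\Omega,\ \eta(\partial A)=1\}$.

Let $\tilde F$ be the sum of the retained terms, so that $|F-f_0-\tilde F|\le N\rho$. Define $\tilde Z$ and $\tilde K$ from $\tilde F$ as $Z$ and $K$ were defined from $F$. Then $\tilde K$ is the coefficient of $\eta$ in $\tilde F$. We claim that
$$|\tilde Z+2\tilde K|\le4\mu.\tag{3.5}$$

Suppose first that some $U_{ij}$ with $1\le i,j\le n$ is retained, and choose one with $i+j$ maximal. It is crossed by every $U_{kl}$ with $(k-i)(l-j)<0$. These include $U_{n+1,0}$, so $\tilde K=0$.

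The straight splits separating $x_i$ from $y_j$ are the $U_{kl}$ with $k>i,\ l\le j$ or with $k\le i,\ l>j$. By Step 2 and maximality, only $U_{n+1,j}$ and $U_{i,n+1}$ among them can be retained. The bijection $T\mapsto T+\{x_i,y_j\}$ therefore reverses $\eta$ and changes $\tilde F$ by at most $4\mu$. This gives (3.5).

Suppose next that no such $U_{ij}$ is retained. Put $s_i=\chi_{U_{i0}}$ and $t_j=\chi_{U_{0j}}$. As $T$ varies, the $2n+1$ signs $s_i,t_j,\eta$ take all possible values, and
$$\tilde F=\tilde K\eta+\sum_{i=1}^ns_i(a_i+\eta a_i')+\sum_{j=1}^nt_j(c_j+\eta c_j').$$
Here $a_i,a_i',c_j,c_j'$ are the coefficients of $U_{i0},U_{i,n+1},U_{0j},U_{n+1,j}$ in $\tilde F$. Minimizing over $s_i$ and $t_j$ yields
$$|\tilde Z+2\tilde K|\le2\sum_i\min(|a_i|,|a_i'|)+2\sum_j\min(|c_j|,|c_j'|).$$
For $1\le k<i\le n$, the splits $U_{i0}$ and $U_{k,n+1}$ cross. So the first sum has at most one nonzero term, and likewise the second. This proves (3.5).

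Restoring the discarded terms, we obtain
$$|Z+2K|\le4\mu+4N\rho.\tag{3.6}$$

*Step 4: contradiction.* The quarter turn of the square exchanges $H$ and $K$ and fixes $M$. By Lemma 1, therefore, $|K|\le|M|\le\rho$ with probability at least 1/2. On this event, (3.6) gives $|Z|\le\Theta$, where $\Theta=4\mu+5N\rho$.

By Chebyshev's inequality, $\Pr(|Z|\le2\|\Theta\|)\ge1/4$. Then (2.5) gives $\|Z\|\le24\|\Theta\|$, and (3.6) gives $\|2K\|\le25\|\Theta\|$.

On the other hand, apply (3.1) to the four corners, and subtract the left and right edges of the square from its two diagonals. This gives
$$4[K^2]-4[M^2]=V(nu')-V(nu),$$
which is at least $w/3$ by (c). Combining with (3.3) and (3.4),
$$3^{-1/2}\le500\,n^{-1/4}+125\,N2^n\sqrt{3\varepsilon}.$$
This is false for $n=2^{44}$ and a sufficiently small absolute $\varepsilon$. ∎

### 3.4 Iteration over length scales

Put $u_0=(1,0)$, $u_{j+1}=u_j'$ and $v_j=V(u_j)$. Since $u_{j+2}=2u_j^\perp$, subadditivity gives
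$$v_{j+1}\le2v_j,\qquad q_j:=\frac{v_{j+2}}{2v_j}\le1.$$
We claim that, whenever $2n|u_{k+1}|<L$,
$$q_kq_{k+1}\cdots q_{k+2p}<1-\varepsilon.\tag{3.7}$$

Otherwise every subproduct is at least $1-\varepsilon$. In particular $v_{k+2p+2}\ge\frac{16}9v_{k+2p}$, so $v_{l+2p+1}\ge\frac43v_{l+2p}$ for $l=k$ or $l=k+1$. This is (c) for $u=u_l$. The subproducts $q_lq_{l+2}\cdots q_{l+2p-2}$ and $q_{l+2p-1}$ give (a) and (b), contradicting Lemma 2.

Now $v_jv_{j+1}=2^jv_0v_1\,q_0\cdots q_{j-1}$, with $v_0v_1\le2$. For $|u_{j+2}|<L$, (3.7) gives
$$v_{j+1}^2\le2v_jv_{j+1}\le2^{j+2}(1-\varepsilon)^{\lfloor j/(2p+1)\rfloor}.$$
Define $\delta$ by $2^{-2\delta(2p+1)}=1-\varepsilon$. Then
$$V((r,0))\le C\,r^{1-2\delta}\tag{3.8}$$
for powers of two $r\le L/2$. Binary expansion and subadditivity extend this to all $r\le L$, with a larger absolute $C$.

### 3.5 From defects to the antiperiodic condition

Let $\mathcal Z=\{A:\partial A=\emptyset\}$, with minimizer $A^*(J)$. It consists of four cosets of $\mathcal B$, labeled by the winding parities $(h_1,h_2)$. Put $\phi=h_1+h_2$ modulo 2, and let
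$$G=\min\{J(A):A\in\mathcal Z,\ \phi(A)\ne\phi(A^*)\}-J(A^*).$$

Let $P_r$ be a horizontal dual segment of $r$ edges. Let $b_r$ be the probability of the event
$$\mathcal E_r=\{\phi(A^*(J^{P_r}))\ne\phi(A^*(J))\}.$$
The segment $P_L$ is a cycle with $\phi=1$, so $b_L=1$. Gauge and translation invariance give $b_r\le b_{r-1}+b_1$. Take the smallest $r$ with $b_r\ge1/8$. Then either $r=1$, or $1<r<L$ and $b_r<1/4$.

Write $P=P_r$ and $A'=A^*(J^P)$. By (2.1), the defect energy for the two ends of $P$ is $D=J(A'+P)-J(A^*)$. Define
$$W(J)=\min_{A\in\mathcal Z,\ \phi(A)=0}J(A^*+P+A)-J(A^*).$$
Then $W\ge D$, with equality outside $\mathcal E_r$. Again by (2.1),
$$W(J^P)=\min_{A\in\mathcal Z,\ \phi(A)=0}J(A'+A)-J(A'+P).$$
Hence
$$G=W(J^P)+D\quad\text{on }\mathcal E_r.\tag{3.9}$$

If $r=1$ and $P=\{b\}$, both terms in (3.9) are at most $|J_b|$. Since $\Pr(|J_b|>4)\le1/16$, we get $\Pr(G\le8)\ge1/16$.

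If $r>1$, put $\sigma=\|D\|$. By Theorem 2(i), $Q(s)=\Pr(W\ge s)$ is log-concave. Symmetry of $D$ and Chebyshev's inequality give
$$Q(0)\ge\tfrac12,\qquad Q(3\sigma)\le\tfrac14+\tfrac1{18}<\tfrac13.$$
Therefore $Q(27\sigma)\le\frac13(\frac23)^8<\frac1{32}$. Also $\Pr(D\ge4\sigma)\le\frac1{32}$. So (3.9) gives $\Pr(G\le31\sigma)\ge1/16$.

In either case, by (3.8), $\Pr(G\le s)\ge1/16$ for some $s\le CL^{1/2-\delta}$.

Finally, $G$ is the absolute difference between the minima of two cosets with different $\phi$. There are four such pairs. By (2.1) and rotation, each absolute difference has the law of $E_W/2$. Thus $\Pr(E_W/2\le s)\ge1/64$, and (2.5) gives $\|E_W\|\le384\,s$. This proves Theorem 1. ∎

## §4. Relation to the Fractal Dimension

Let $\ell$ be the number of bonds on the wall, that is, the bonds satisfied in exactly one of the two ground states.

**Theorem 3.** *For Gaussian couplings,*
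$$[E_W^2]\le\frac{4[\ell]}L,\qquad[\ell]\le1+CL^2(\log L)^2\,[E_W].$$
*The second inequality also holds for the boundary condition of ref. [3].*

*Proof.* The first inequality uses the degree argument of ref. [8]. The function $X=(E_{AP}-E_P)/2$ is Lipschitz in $J$, and $|\nabla X|^2=\ell$ almost everywhere. It is odd under reversal of each of $L$ disjoint parallel seams. Every term of its Hermite expansion therefore has degree at least $L$. Hence $[|\nabla X|^2]\ge L[X^2]$.

The second uses a uniform shift of the couplings relative to the ground state, a perturbation familiar from numerical work [14]. Write $E_W=2X$, with $X$ as in (2.2) and $\mathcal A\subset\mathcal C$. On the torus, $\mathcal A$ is the antiperiodic coset and $\mathcal C=\mathcal B\cup\mathcal A$. For ref. [3], $\mathcal C=\mathcal B$, and $\mathcal A$ describes the spin flips that contain one edge column and avoid the opposite one.

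Let $N_b$ be the number of bonds, and let $\Gamma=\{J:J(A)\ge0\ \forall A\in\mathcal C\}$. If $J-t\mathbf 1\in\Gamma$ with $t>0$, then $X\ge t\ell$. Gauge invariance and a Gaussian shift give
$$\Pr(X\ge t\ell)\ge\big[e^{-t\sum_bJ_b-N_bt^2/2}\,\big|\,\Gamma\big]\ge e^{-N_b(t+t^2/2)}.$$
The last step uses Jensen's inequality and the fact that conditioning on $\Gamma$ does not change the law of $\sum_b|J_b|$. It follows that $\Pr(X<t\ell)\le2N_bt$ for all $t>0$.

Put $s=2[X]\log_2N_b$. Since $Q(0)=1$ and $Q(2[X])\le1/2$, Theorem 2(i) gives $Q(s)\le1/N_b$. Therefore
$$[\ell]\le1+\sum_{k=1}^{N_b}\Pr(\ell\ge k,\ X<s)\le1+2N_bs\,(1+\ln N_b).\qquad∎$$

Whenever the exponents exist for the periodic system, with $[\ell]\sim L^{D_W}$, we obtain
$$D_W-2\le\theta_S\le\frac{D_W-1}2.$$
The numerical value $D_W=1.27319(9)$ [5] would give $-0.73\le\theta_S\le0.14$.

## §5. Concluding Remarks

We have shown that the Fisher–Huse bound is strict in two dimensions, by a power of the system size. The proof rests on two properties that hold at every scale. Convexity prevents a sector difference from being much smaller than its mean with sizable probability. The exchange relation would force exactly this if the variance grew linearly.

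The result has clear limits. The value of $\delta$ is far too small to be of numerical use, and the negative sign of $\theta_S$ seen in simulations remains unproved. Theorem 1 uses the symmetries of the torus and does not cover the free boundaries of ref. [3]. The $\pm J$ model is excluded because its distribution is not log-concave. Theorem 2 holds in every dimension, but extending Theorem 1 to three dimensions by this method would require a substitute for Lemma 1.
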